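\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\q}{\mathbf q}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\X}{\mathbf X}
\newcommand{\bj}{\mathbf j}
\newcommand{\bc}{\mathbf c}
\newcommand{\bv}{\mathbf v}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{question}{Question}
\allowdisplaybreaks

\title{The inhomogeneous Duffin--Schaeffer problem\\ with thin targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
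\maketitle

\begin{abstract}
We study how thin the targets in the inhomogeneous Duffin--Schaeffer problem may be in dimension $m\ge2$. For convex targets that move and change shape freely, subject to a mild condition on their widths, we prove an almost sure asymptotic formula for the number of coprime solutions. The error term has the optimal exponent $1/2$, and the result covers all systems of $m\geq 2$ linear forms. This strengthens a theorem of Hauke and Ram\'irez, which gives infinitely many solutions for moving cubes when $m\ge3$. For boxes with a fixed centre and radii $\psi_1\le\dots\le\psi_m\le 1/2$ we find the exact threshold: the condition $\psi_2\cdots\psi_m\ll\exp(-\kappa(\log\log 1/\psi_1)^2)$ guarantees the Duffin--Schaeffer dichotomy for all centres if and only if $\kappa\ge1/2$. In particular, the dichotomy for unrestricted boxes fails in every dimension $m\ge2$.
\end{abstract}

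\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $m,n\in\NN$. Suppose that to each $\q\in\ZZ^n\setminus\{\mathbf 0\}$ we attach a \emph{target} $K_\q\subset\RR^m$, which is a bounded convex set of positive volume or is empty. For $\X\in[0,1]^{n\times m}$ we are interested in the solutions $(\bj,\q)\in\ZZ^m\times\ZZ^n$ of
\begin{equation}\label{eq:problem}
\q\X-\bj\in K_\q,\qquad \gcd(j_i,\q)=1\quad(i=1,\dots,m).
\end{equation}
With $q=\gcd(\q)$ and $\lambda$ denoting Lebesgue measure, the mean number of solutions for a given $\q$ is
\[
\mu_\q=\Big(\frac{\varphi(q)}q\Big)^m\lambda(K_\q).
\]
If $\sum\mu_\q$ converges, then almost every $\X$ has finitely many solutions. The Duffin--Schaeffer problem asks when divergence gives infinitely many for almost every $\X$.

For $n=1$ and cubes centred at the origin, it always does. This is due to Pollington and Vaughan~\cite[1990]{PV} for $m\ge2$ and to Koukoulopoulos and Maynard~\cite[2020]{KM} for $m=1$. In the latter case Koukoulopoulos, Maynard and Yang~\cite[2024]{KMY} counted the solutions with an almost square-root error. Hauke and Ram\'irez~\cite[2024]{HR} obtained infinitely many solutions for cubes with arbitrary moving centres when $n=1$ and $m\ge3$. They disproved that statement for $m=1$ and conjectured it for $m=2$. It has since emerged that the case $m=1$ fails even for a fixed non-zero rational centre, see He and Liao~\cite[2026]{HL}. Allen, Hauke-Treuer and Ram\'irez~\cite[2026]{AHR} settled the related problem for squares with a fixed centre and no coprimality condition.

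Our first result allows every $m\ge2$ and $n\ge1$, lets the targets change shape as they move, and counts the solutions. Let $\pi_i$ be the $i$th coordinate projection. Define the \emph{reduced widths}
\[
\rho_{\q,i}=\frac{\varphi(q)}{q}\,\lambda(\pi_iK_\q)\qquad(i=1,\dots,m),
\]
and let $\sigma_\q$ be the second smallest of these $m$ numbers. Let $\mathcal N(Q,\X)$ be the number of solutions of~\eqref{eq:problem} with $0<|\q|\le Q$, and put $\Psi(Q)=\sum_{0<|\q|\le Q}\mu_\q$. Throughout, $\log x=\max\{1,\ln x\}$.

\begin{thm}\label{thm:moving}
Let $m\ge2$ and $n\ge1$. Suppose that all reduced widths are at most $1$ and that, for some $\alpha>0$, the non-empty targets satisfy
\begin{equation}\label{eq:shape}
\sigma_\q\ll\exp\Big(-\alpha\sqrt{\log(1/\mu_\q)}\Big).
\end{equation}
If $\Psi(Q)\to\infty$, then for almost every $\X$ and every $\eps>0$,
\[
\mathcal N(Q,\X)=\Psi(Q)+O\Big(\Psi(Q)^{1/2}\exp\big(\eps\sqrt{\log\Psi(Q)}\big)\Big)\qquad(Q\to\infty).
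\]
\end{thm}

Condition~\eqref{eq:shape} asks that a small target be somewhat thin in a second direction. One would like to know whether such a condition is needed, and if so, how thin is thin enough. We answer this for boxes with a fixed centre. Given $\y\in\RR^m$ and $\bpsi=(\psi_1,\dots,\psi_m):\NN\to[0,\frac12]^m$, let $W_m'(\y,\bpsi)$ be the set of $\x\in[0,1]^m$ for which
\[
|qx_i-j_i-y_i|<\psi_i(q),\qquad\gcd(j_i,q)=1\qquad(i=1,\dots,m)
\]
has infinitely many solutions $(\bj,q)\in\ZZ^m\times\NN$. Here $\mu_q=(2\varphi(q)/q)^m\psi_1(q)\cdots\psi_m(q)$. Write $\psi_{\min}(q)$ for the smallest radius and $\Pi(q)$ for the product of the other $m-1$ radii, and consider the condition
\begin{equation}\label{eq:kappa}
\Pi(q)\ll\exp\bigg(-\kappa\Big(\log\log\frac1{\psi_{\min}(q)}\Big)^2\bigg)\qquad\text{whenever }\psi_{\min}(q)>0.
\end{equation}

\begin{thm}\label{thm:fixed}
Let $m\ge2$ and $\y\in\RR^m$. If $\bpsi$ satisfies~\eqref{eq:kappa} with $\kappa=\frac12$, then
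\[
\lambda\big(W_m'(\y,\bpsi)\big)=
\begin{cases}0&\text{if }\sum_q\mu_q<\infty,\\ 1&\text{if }\sum_q\mu_q=\infty.\end{cases}
\]
\end{thm}

The constant $\frac12$ cannot be lowered, however large the dimension.

\begin{thm}\label{thm:counter}
Let $m\ge2$ and $0<\kappa<\frac12$, and let $\y\in\RR^m$ have a non-zero rational coordinate. There is a $\bpsi$ satisfying~\eqref{eq:kappa} for which $\sum_q\mu_q=\infty$ and $\lambda(W_m'(\y,\bpsi))=0$.
\end{thm}

\subsection{Consequences, remarks and open questions}

\subsubsection*{Cubes, weights and linear forms}

For a cube of radius $\psi(\q)$ we have $\sigma_\q=\mu_\q^{1/m}$. Replacing $\psi(\q)$ by $\min\{\psi(\q),q/(2\varphi(q))\}$ preserves divergence, so Theorem~\ref{thm:moving} gives the following.

\begin{cor}
Let $m\ge2$ and $n\ge1$, and let the $K_\q$ be cubes with arbitrary centres and arbitrary radii. If $\sum\mu_\q=\infty$, then~\eqref{eq:problem} has infinitely many solutions for almost every $\X$.
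\end{cor}

This special case contains Theorems~1 and~3 and Conjecture~1 of~\cite{HR}. It also removes the requirement in their Theorem~3 that the centre depend only on $\gcd(\q)$. Theorem~\ref{thm:moving} applies equally to moving boxes with sides $\psi(\q)^{w_1},\dots,\psi(\q)^{w_m}$, where $\psi\le1$ and at least two of the weights $w_i\ge0$ are positive.

\subsubsection*{The error term}

The exponent $1/2$ in Theorem~\ref{thm:moving} is best possible. Take $n=1$, with $K_q=[0,1)^m$ for $q=2,4,8,\dots$ and all other targets empty. There is a solution with $q=2^k$ exactly when the $k$th binary digit of every $x_i$ is $1$. By the law of the iterated logarithm, the error is almost surely not $O(\Psi(Q)^{1/2})$.

\subsubsection*{The threshold for a moving target}

Hauke-Treuer and Ram\'irez~\cite[Theorem~2]{HTR} observed that thin rectangles obstruct the removal of monotonicity in the homogeneous problem without coprimality, and suggested that a relation between diameter and volume might be needed. Theorems~\ref{thm:fixed} and~\ref{thm:counter} give such a relation for the coprime inhomogeneous problem. For moving boxes we know that~\eqref{eq:shape} is sufficient and that~\eqref{eq:kappa} with $\kappa<\frac12$ is not. We have not closed this gap.

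\begin{question}
Does Theorem~\ref{thm:fixed} remain true when $\y$ depends on $q$?
\end{question}

\section{Proof of Theorem \ref{thm:moving}}

\subsection{Proof strategy and insights}

Non-proportional vectors $\q$ behave independently, so until the last step we take $n=1$ and $q\in\NN$. We ignore empty targets and assume, as we may, that the others are closed. On $\TT^m=(\RR/\ZZ)^m$ put
\[
f_q(\x)=\sum_{\substack{\bj\in\ZZ^m\\ \gcd(j_i,q)=1\ \forall i}}\mathbf 1_{K_q}(q\x-\bj),\qquad\text{so that}\qquad\int f_q=\mu_q.
\]
We call the classes $\bj\bmod q$ in this sum the \emph{numerators} of $f_q$. For the rest of the paper, a pair $q,r$ comes with the notation
\[
g=\gcd(q,r),\qquad a=q/g,\qquad b=r/g,\qquad h=\max\{a,b\}.
\]
As usual, $\tau$ counts divisors and $\omega$ counts distinct prime factors. Implied constants may depend on $m$, on $\eps$, and on the constants in the hypotheses.

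The covariance of $f_q$ and $f_r$ has two parts. The first is a GCD sum at exponent $\frac12$, whose growth is absorbed by the widths of the targets. This use of small widths appears in~\cite{HTR,TZ}. The second is a GCD sum at exponent $1$, and it is the obstacle in dimension two. For a fixed centre, one can delete numerators according to a rational approximation of the centre, as in~\cite{AHR}. A moving target has no such approximation. Instead we record the large overlaps in a graph and show that its $4$-cycles are rigid. This forces the large overlaps into few residue classes, which we delete.

The following bounds are of the type studied by G\'al~\cite{Gal} and by Bondarenko and Seip~\cite{BS}. They are proved in Appendix~\ref{sec:app}. Put
\[
u_R(k)=\prod_{p\mid k,\ p\le R}\frac{\ln R}{\ln p}.
\]

\begin{lem}\label{lem:gcd}
Fix $C\ge1$ and $\eps>0$. Let $R$ exceed a suitable absolute constant, and let $\cQ\subset\NN$ with $\#\cQ\le R^3$. Then for all $x_q\ge0$,
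\[
\sum_{q,r\in\cQ}C^{\omega(ab)}G(ab)\,x_qx_r\ll B\sum_{q\in\cQ}x_q^2
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $G(k)=k^{-1/2}$ and $B=\exp(\eps\sqrt{\log R})$;
\item[(ii)] $G(k)=k^{-1+3/\log\log R}$ and $B=(\log\log R)^{O(1)}$;
\item[(iii)] $G(k)=(k\,u_R(k))^{-1/2}$ if $k$ has no prime factor above $R$, $G(k)=0$ otherwise, and $B=(\log R)^{O(1)}$.
\end{enumerate}
\end{lem}

\subsection{The overlap estimate}

\begin{lem}\label{lem:overlap}
For every $m\ge1$ and all $q,r$,
\[
\Big|\int f_qf_r-\mu_q\mu_r\Big|\le6^{m\omega(ab)}\sum_{J\subsetneq\{1,\dots,m\}}\min\bigg\{\frac{\mu_q}{a^{m-|J|}}\prod_{i\in J}\rho_{r,i},\ \frac{\mu_r}{b^{m-|J|}}\prod_{i\in J}\rho_{q,i}\bigg\}.
\]
\end{lem}

\begin{proof}
Let $l=gab$ and $w(\bc)=\lambda((bK_q+\bc)\cap aK_r)$. Sorting the terms $\bj$ of $f_q$ and $\mathbf k$ of $f_r$ by the value of $\bc=b\bj-a\mathbf k$ gives
\begin{equation}\label{eq:unfold}
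\int f_qf_r=l^{-m}\sum_{\bc\in\ZZ^m}w(\bc)\prod_{i=1}^m\nu(c_i),
\end{equation}
where $\nu(c)$ counts the solutions of $bj-ak=c$ with $0\le j<q$ and $\gcd(j,q)=\gcd(k,r)=1$. The solutions of the equation are $(j_0+at,k_0+bt)$ with $t\bmod g$. As in~\cite{PV}, the Chinese remainder theorem yields
\begin{equation}\label{eq:nu}
\nu(c)=\varphi(g)\prod_{p\mid ab}(1-\mathbf 1_{p\mid c})\prod_{p\mid g,\ p\nmid ab}\frac{p-2+\mathbf 1_{p\mid c}}{p-1}.
\end{equation}
Expand this as $\sum_d\xi_d\mathbf 1_{d\mid c}$. Then
\[
\sum_d\frac{\xi_d}d=\frac{\varphi(q)\varphi(r)}l,\qquad
\sum_d\frac{|\xi_d|}d\le3^{\omega(ab)}\frac{\varphi(q)\varphi(r)}l,\qquad
\sum_d|\xi_d|=2^{\omega(ab)}\varphi(g).
\]

Let $\pi_J$ be the projection to the coordinates in $J$. Davenport's lemma~\cite{Dav} states that the number of integer points in a non-empty compact convex set $D\subset\RR^m$ differs from $\lambda(D)$ by at most $\sum_{J\subsetneq\{1,\dots,m\}}\lambda(\pi_JD)$, where the term $J=\emptyset$ is $1$. The sets $\{w\ge t\}$ with $t>0$ are compact, and convex by the Brunn--Minkowski inequality. Rescaling them and integrating over $t$, we obtain
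\[
\bigg|\sum_{\bc:\ d_i\mid c_i\,\forall i}w(\bc)-\frac{\int w}{d_1\cdots d_m}\bigg|\le\sum_J\frac{W_J}{\prod_{i\in J}d_i},\qquad W_J=\int_{\RR^J}\ \sup_{\pi_J\bc=\mathbf z}w(\bc)\,d\mathbf z.
\]
Since $\int w=(ab)^m\lambda(K_q)\lambda(K_r)$, the main terms contribute exactly $\mu_q\mu_r$ to~\eqref{eq:unfold}.

If $\pi_J\bc=\mathbf z$, then $w(\bc)$ is at most the measure of $\{\x\in bK_q:\pi_J\x+\mathbf z\in\pi_J(aK_r)\}$. Hence $W_J\le\lambda(bK_q)\lambda(\pi_J(aK_r))$, and the contribution of $J$ to~\eqref{eq:unfold} is at most
\[
\frac{3^{m\omega(ab)}}{l^m}\varphi(g)^{m-|J|}\Big(\frac{\varphi(q)\varphi(r)}l\Big)^{|J|}W_J
\le3^{m\omega(ab)}\Big(\frac{\varphi(g)}{\varphi(q)}\Big)^{m-|J|}\mu_q\prod_{i\in J}\rho_{r,i}.
\]
Now $\varphi(g)/\varphi(q)\le1/\varphi(a)\le2^{\omega(a)}/a$. The other bound in the minimum follows by symmetry.
\end{proof}

From now on in this section, $m\ge2$ and all reduced widths are at most $1$, so that $\mu_q\le1$. Separating the terms with $|J|=m-1$ from the others gives $\int f_qf_r=\mu_q\mu_r+O(E_1+E_2)$, where
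\[
E_1=6^{m\omega(ab)}\sqrt{\frac{\mu_q\mu_r\sigma_q\sigma_r}{ab}},\qquad
E_2=6^{m\omega(ab)}\min\Big\{\frac{\mu_q}{a^2},\frac{\mu_r}{b^2}\Big\}.
\]
Let $Y$ be a large power of $2$. We call the pair $q,r$ \emph{tight} if
\[
h>Y^{16}\qquad\text{and}\qquad\max\{\sigma_q,\sigma_r\}\le(2h)^{-30m}.
\]

\begin{lem}\label{lem:sum}
Let $\cQ$ be a finite set with $\Psi=\sum_{q\in\cQ}\mu_q\le Y$.
\begin{enumerate}
\item[(a)] For any numbers $\sigma_q\in[0,1]$ satisfying~\eqref{eq:shape}, the sum of $E_1$ over $\cQ^2$ is $\ll\Psi\exp(\eps\sqrt{\log Y})$.
\item[(b)] If $\sigma_q\ll\exp(-\alpha(\log\log1/\mu_q)^2)$ for some $\alpha>0$, then the sum of $E_2$ over the pairs in $\cQ^2$ that are not tight is $\ll\Psi(\log Y)^{O(1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry we consider only pairs with $\mu_q\le\mu_r$.

(a) We may assume $\eps<\alpha/2$. If $\lceil\sqrt{\log1/\mu_q}\,\rceil=k$, then $q$ and $r$ lie among the at most $Ye^{k^2}$ elements of $\cQ$ with $\mu\ge e^{-k^2}$. By Lemma~\ref{lem:gcd}(i), these pairs contribute $\ll\Psi\exp(\eps\sqrt{\log Y}+\eps k-\alpha k/2)$. Now sum over $k$.

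(b) We have $E_2\le6^{m\omega(ab)}\mu_r/(ab)$, and $r,a,b$ determine $q$. So the pairs with $h\le Y^{16}$ contribute $\ll\Psi(\log Y)^{O(1)}$.

The other pairs that are not tight satisfy $h\gg\exp(\alpha'(\log\log1/\mu_r)^2)$ for some fixed $\alpha'\in(0,1]$. As $t\exp(-\alpha'(\log\log t)^2)$ is increasing, it follows that $h\mu_r/\mu_q\gg\exp(\alpha'(\log\log1/\mu_q)^2)$. Thus for $0<\delta\le\frac12$,
\[
\min\Big\{\frac{\mu_q}{a^2},\frac{\mu_r}{b^2}\Big\}
\le\frac{\sqrt{\mu_q\mu_r}}{ab}\Big(\frac{\mu_qb^2}{\mu_ra^2}\Big)^{\delta}
\ll\frac{\sqrt{\mu_q\mu_r}}{(ab)^{1-3\delta}}\exp\big(-\alpha'\delta(\log\log1/\mu_q)^2\big).
\]
Let $k_0=\lceil\log\log Y\rceil$ and group the pairs by $k=\max\{k_0,\lceil\log\log1/\mu_q\rceil\}$. Take $\delta=1/k$ and $R=\exp(e^k)$. The group involves at most $YR\le R^2$ integers. By Lemma~\ref{lem:gcd}(ii) it contributes $\ll\Psi k_0^{O(1)}$ if $k=k_0$, and $\ll\Psi k^{O(1)}e^{-\alpha'k}$ if $k>k_0$.
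\end{proof}

\subsection{Deleting numerators}

The tight pairs are handled by the next proposition, which assumes nothing about the positions of the targets.

\begin{prop}\label{prop:prune}
Suppose that $\rho_{q,1},\rho_{q,2}\le\sigma_q$ for all $q$. One can delete a proportion $O(Y^{-2})$ of the numerators of each $f_q$ so that the resulting functions $f_q^*$ satisfy
\[
\int f_q^*f_r^*\ll h^{-3}\min\{\mu_q,\mu_r\}
\]
for every tight pair. Consequently, for any set $\cQ$, the sum of $\int f_q^*f_r^*$ over the tight pairs in $\cQ^2$ is $O(\sum_{q\in\cQ}\mu_q)$.
\end{prop}

For fixed $g$, put $\gamma=\varphi(g)/g$ and $F(c)=\prod_{p\mid g,\,p\nmid c}(1-1/p)$. Directly from the definition, for all integers $c,c',k$,
\begin{equation}\label{eq:F}
F(c+c')\ge F(c)F(c'),\qquad F(kc)\ge F(c),\qquad F(c)\le\gamma|c|\ \text{ if }c\ne0.
\end{equation}

\begin{lem}\label{lem:allbutone}
The sum of $F(c)$ over the integers in an interval of length $D$, with one largest term omitted, is $\ll\gamma D+(\gamma D)^{1/3}$.
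\end{lem}

\begin{proof}
We may assume $D\ge1$. Write $F=\gamma F_1F_2$, where $F_1(c)$ and $F_2(c)$ are the products of $(1-1/p)^{-1}$ over the primes $p\mid\gcd(c,g)$ with $p\le D$ and $p>D$ respectively. Then $F_1\ll\log D$. Also $\sum_cF_1(c)\le\sum_d(D/d+1)/\varphi(d)\ll D$, where $d$ runs over the divisors of $\prod_{p\le D}p$.

A prime $p>D$ divides at most one of our integers, so $\prod_cF_2(c)\le1/\gamma$. With at most one exception, therefore, $F_2(c)\le\gamma^{-1/2}$, and then $F_2(c)\le1+\gamma^{-1/2}\ln F_2(c)$. The sum of $F$ over these $c$ is $\ll\gamma D+\gamma^{1/2}\log D\log(1/\gamma)$, which is acceptable. Omitting a largest term in place of the exception does not increase the sum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prune}]
Fix $g$ and a power of two $A>Y^{16}$, and consider the tight pairs with this $g$ and with $A/2<h\le A$. In~\eqref{eq:unfold} only the $\bc$ with $c_i\in I_i=\pi_i(aK_r-bK_q)$ contribute. Since $\gamma\le A\varphi(q)/q$, and likewise for $r$, we have
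\begin{equation}\label{eq:windows}
\gamma\lambda(I_i)\le2A^2\quad\text{for all }i,\qquad\gamma\lambda(I_i)\le2A^{2-30m}\quad\text{for }i=1,2.
\end{equation}

\emph{The graph.} Put $\eta=A^{-4m-3}$. For each of our pairs, join $a$ and $b$ by an edge if both $I_1$ and $I_2$ contain an integer with $F\ge\eta$. In that case let $\bc(a,b)\in\ZZ^2$ have as its $i$th coordinate a maximiser of $F$ in $I_i$, chosen so that $\bc(b,a)=-\bc(a,b)$. The \emph{label} of this edge at $a$ is $b^{-1}\bc(a,b)\in(\ZZ/a\ZZ)^2$. To \emph{cut} the edge at $a$ is to delete all numerators of $f_{ga}$ for which $(j_1,j_2)\bmod a$ equals this label. Cutting at either end removes from~\eqref{eq:unfold} all terms with $(c_1,c_2)=\bc(a,b)$.

Suppose that every edge has been cut at one of its ends. By~\eqref{eq:nu} we have $\nu(c)\le A^2\varphi(g)F(c)$, and clearly $l^{-m}\varphi(g)^mw\le\min\{\mu_q,\mu_r\}$. In every surviving term there is an $i\in\{1,2\}$ such that either $c_i$ is not the chosen maximiser or $F<\eta$ at all integers of $I_i$. So Lemma~\ref{lem:allbutone} and~\eqref{eq:windows} give
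\[
\int f_q^*f_r^*\ll\min\{\mu_q,\mu_r\}A^{2m}A^{2(m-1)}\big(\eta+A^{(2-30m)/3}\big)\ll A^{-3}\min\{\mu_q,\mu_r\}.
\]
It remains to cut all edges using few labels.

\emph{Rigidity of $4$-cycles.} Suppose that $a$ and $a'$ are both joined to $b$ and to $b'$. For $i\in\{1,2\}$ consider the integer
\[
e=a'b'c_i(a,b)-a'b\,c_i(a,b')-ab'c_i(a',b)+ab\,c_i(a',b').
\]
Choose a point $y_v\in\pi_iK_{gv}$ for each vertex $v$. Then $c_i(a,b)$ lies within $2A^{2-30m}/\gamma$ of $ay_b-by_a$, and these approximations cancel when substituted into $e$. Using~\eqref{eq:F}, we get
\[
\gamma|e|\le8A^{4-30m}<\eta^4\le F(e),
\]
and hence $e=0$. Reducing modulo $a$, we see that the labels at $a$ of the edges to $b$ and $b'$ agree modulo $a/\gcd(a,a')$.

\emph{Every non-empty induced subgraph has a vertex with $O(A^{3/4})$ distinct labels.} We count paths of length two, in the manner of K\H{o}v\'ari, S\'os and Tur\'an. Suppose that each vertex has at least $D\ge1$ labels. Fix a vertex $a$ and $D$ neighbours giving distinct labels at $a$. Each of them has at least $D$ neighbours. By the last paragraph, a given $a'$ is joined to at most $\min\{D,\gcd(a,a')^2\}\le D^{1/2}\gcd(a,a')$ of them. Therefore
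\[
D^2\le D^{1/2}\sum_{a'\le A}\gcd(a,a')\le D^{1/2}A\tau(a),
\]
and $D\ll A^{3/4}$.

\emph{The cost.} First cut each edge having an end $\le A^{7/8}$ at its other end, which exceeds $A/2$. This uses at most $A^{7/8}$ labels at each such end. In the graph on the vertices above $A^{7/8}$, repeatedly pick a vertex with $O(A^{3/4})$ labels, cut all its edges there, and remove it. Do this for every $g$ and $A$. A label at $a$ costs $f_{ga}$ a proportion at most $\varphi(a)^{-2}$ of its numerators, and for a given $q$ the value of $a$ determines $g$. Since $\sum_{a>t}\varphi(a)^{-2}\ll1/t$, the proportion deleted from $f_q$ is
\[
\ll\sum_{A}\bigg(\sum_{a>A/2}\frac{A^{7/8}}{\varphi(a)^2}+\sum_{a>A^{7/8}}\frac{A^{3/4}}{\varphi(a)^2}\bigg)\ll\sum_AA^{-1/8}\ll Y^{-2}.
\]
The last assertion of the proposition follows from $\sum_{a,b}\max\{a,b\}^{-3}<\infty$.
\end{proof}

\subsection{Finishing the proof}

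\begin{proof}[Proof of Theorem~\ref{thm:moving}]
Split the vectors $\q$ into finitely many classes, according to the sign of the first non-zero entry and the positions of the two smallest reduced widths. A class with convergent $\sum\mu_\q$ almost surely contributes a bounded amount. It therefore suffices to treat one class with divergent sum, and we may assume that the positions are $1$ and $2$.

Write $\q=q\bv$ with $\bv$ primitive. The solutions belonging to $\q$ are counted by $f_q(\bv\X)$, where $f_q$ is formed with the target $K_\q$. Distinct $\bv,\bv'$ are now linearly independent, so $\X\mapsto(\bv\X,\bv'\X)$ is a surjective homomorphism of tori. Hence $\bv\X$ and $\bv'\X$ are independent and uniform in $\TT^m$.

List the vectors with non-empty target in order of increasing norm, and attach to each the running sum of the $\mu_\q$ up to and including it. Let $Y=2^k$, retain the vectors with running sum at most $Y$, and apply Proposition~\ref{prop:prune} for each $\bv$. The number of deleted solutions is an integer with mean $O(1/Y)$. So almost surely it is zero for all large $k$.

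For $I\subset(0,Y]$, let $S_I$ count the undeleted solutions whose vector has running sum in $I$, and let $\Psi_I$ be the sum of the corresponding $\mu_\q$. Then $\int S_I\ge(1-O(Y^{-2}))\Psi_I$. To bound $\int S_I^2$, use Proposition~\ref{prop:prune} for the tight pairs with a common $\bv$. For all other pairs use $f^*_q\le f_q$, together with independence or Lemma~\ref{lem:sum}. We obtain
\[
\int(S_I-\Psi_I)^2\ll\Psi_I\exp(\eps\sqrt{\log Y}).
\]
Sum this over the dyadic intervals $I=(i2^d,(i+1)2^d]\subset(0,Y]$, with integers $i,d\ge0$. By Markov's inequality and the Borel--Cantelli lemma, almost surely
\[
\sum_I(S_I-\Psi_I)^2\le k^3Y\exp(\eps\sqrt{\log Y})
\]
for all large $k$. For an integer $t\le Y$, the interval $(0,t]$ is a disjoint union of at most $k+1$ dyadic intervals, and $\Psi_{(0,t]}=t+O(1)$. The Cauchy--Schwarz inequality gives
\[
S_{(0,t]}=t+O\big(k^2Y^{1/2}\exp(\tfrac\eps2\sqrt{\log Y})\big).
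\]
Finally, take $Y/2<\Psi(Q)\le Y$. Then $\mathcal N(Q,\X)$ lies between the values of $S_{(0,t]}$ at $t=\lfloor\Psi(Q)\rfloor$ and $t=\lceil\Psi(Q)\rceil$.
\end{proof}

\section{Proof of Theorem \ref{thm:fixed}}

Under~\eqref{eq:kappa} the widths are too large to absorb the loss in Lemma~\ref{lem:gcd}(i), so we make a second deletion in the thinnest coordinate. As in~\cite{AHR}, we combine shift-reduced fractions, which go back to Schmidt~\cite{Sch}, with a count of a Bohr set. Full shift-reduction would delete too much here, so we delete only the numerators whose common factor with $q$ is large in the sense of $u_R$. The Bohr set is exploited through the following inequality, proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:young}
There is an absolute constant $C$ such that for all finite $\cQ\subset\NN$ and $\mathcal S\subset\NN^2$,
\[
\#\{(q,r)\in\cQ^2:(a,b)\in\mathcal S\}\le(\#\cQ)^{6/5}\bigg(\sum_{(a,b)\in\mathcal S}\tau(ab)^C\bigg)^{2/5}.
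\]
\end{lem}

Only the divergence case needs proof. After passing to a divergent subseries and permuting the coordinates, we may assume $0<\psi_1(q)\le\dots\le\psi_m(q)$ for all $q$ under consideration. Factor
\[
f_q(\x)=U_q(x_1)V_q(x_2,\dots,x_m),\qquad\rho_q=\int U_q=\frac{2\psi_1(q)\varphi(q)}q,\qquad v_q=\int V_q.
\]

\subsection{The thinnest coordinate}

For powers of two $H\ge2$ and $L\ge1$, let $\mathcal C(H,L)$ be the set of $q$ with $1/(2H)<\psi_1(q)\le1/H$ and $L\le q/\varphi(q)<2L$. Put
\[
R=HL\log(HL),\qquad\ell=\log\log R,\qquad\Gamma=\exp\big(\tfrac12\ell^2-\ell^{5/4}\big).
\]
The lattice $\Lambda=\{(t/H,\,ty_1+c):t,c\in\ZZ\}$ has covolume $1/H$. Let $(t,c)=(t_0,c_0)$ give a shortest non-zero vector in the maximum norm, so that $\gcd(t_0,c_0)=1$. For $q\in\mathcal C(H,L)$, form $U_q^\flat$ from $U_q$ by keeping only the numerators $j$ with
\begin{equation}\label{eq:keep}
u_R\big(\gcd(t_0j-c_0,q)\big)\le\Gamma.
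\end{equation}
If $R$ is below a sufficiently large absolute constant, we keep all numerators instead.

\begin{lem}\label{lem:keep}
At least a third of the numerators are kept, and the kept fractions $j/q$ become equidistributed modulo $1$ as $q\to\infty$.
\end{lem}

\begin{proof}
For a random numerator $j$, the events $p\mid t_0j-c_0$ with $p\mid q$ are independent and have probability at most $1/(p-1)$. So the natural logarithm of the left side of~\eqref{eq:keep} is stochastically dominated by $\sum_{p\le R}\beta_p(\ell-\ln\ln p)$, where the $\beta_p$ are independent Bernoulli variables with means $1/(p-1)$. By Mertens' theorem, this sum has mean $\frac12\ell^2+O(\ell)$ and variance $\sim\frac13\ell^3$. Its terms are $O(\ell)$, so the central limit theorem applies. The probability that the sum is at most $\ln\Gamma$ therefore tends to $\frac12$ as $R\to\infty$.

Fix an integer $k\ne0$ and consider the sum of $e^{2\pi ikj/q}$ over the kept $j$. Whether $j$ is kept depends only on $j$ modulo $q_0=\prod_{p\mid q}p$, so the sum vanishes unless $q/q_0$ divides $k$. In that case the largest prime factor $p$ of $q$ tends to infinity with $q$, and eventually $p\nmid k$ and $p^2\nmid q$. Once $j\bmod q/p$ is fixed, all but two classes modulo $p$ are kept or discarded together. Hence the sum is $O(\varphi(q)/p)$, and Weyl's criterion applies.
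\end{proof}

\begin{prop}\label{prop:onedim}
Let $\cQ\subset\mathcal C(H,L)$ be finite and put $M=\sum_{q\in\cQ}\rho_q$. Then
\[
\Big\|\sum_{q\in\cQ}U_q^\flat\Big\|_2\ll M+L^{1/4}\Gamma(\log R)^{O(1)}.
\]
\end{prop}

\begin{proof}
Let $N=\#\cQ\asymp MHL$. If $N>R^3$, then $M\gg N^{2/3}$, and Lemmas~\ref{lem:overlap} and~\ref{lem:gcd}(i) give $\|\sum U_q\|_2^2\le M^2+O(MN^{1/2})\ll M^2$. So assume $N\le R^3$. As $U_q\le1$ almost everywhere, we may also assume that $R$ is large.

The overlap estimate of Hauke and Ram\'irez~\cite[Lemma~2.1]{HR} states that for $q\neq r$, with $D=2\max\{b\psi_1(q),a\psi_1(r)\}$,
\[
\int U_qU_r\ll\mathbf 1_{D>1}\,\rho_q\rho_r\prod_{p\mid ab,\ p>D}\Big(1+\frac1p\Big)+\varphi(g)\min\Big\{\frac{\psi_1(q)}q,\frac{\psi_1(r)}r\Big\}.
\]
In our situation this gives
\begin{equation}\label{eq:HR}
\int U_qU_r\ll\frac{P(a,b)}{(HL)^2}+\frac1{HL\varphi(h)},\qquad P(a,b)=\prod_{p\mid ab,\ p>h/H}\Big(1+\frac1p\Big)\ll\log h,
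\end{equation}
which is also true for $q=r$. We will repeatedly use $\sum_{k\le A}\tau(k)^C\ll A(\log A)^{O(1)}$ for fixed $C$.

\emph{Pairs with $h>R$.} Here $\varphi(h)\gg HL$, so the pairs with $P(a,b)\le e$ contribute $O(M^2)$. Consider the others in a range $A/2<h\le A$, where $A=2R,4R,\dots$, and put $z=A/(2H)$. Then $z\ge\log(HL)$, so $\log A\ll z$. Since $P(a,b)>e$, we have $\omega(ab)>z$ and hence $\tau(ab)^C\le2^{-z}\tau(ab)^{C+1}$. By Lemma~\ref{lem:young}, these pairs contribute
\[
\ll(HL)^{-2}N^{6/5}(2^{-z}A^2)^{2/5}z^{O(1)}\ll M^{6/5}2^{-2z/5}z^{O(1)}.
\]
The sum over $A$ is $O(M^{6/5})$.

\emph{Pairs with $h\le R$.} Split these into $O(\log R)$ ranges $A/2<h\le A$ with $1\le A\le R$. By~\eqref{eq:HR},
\begin{equation}\label{eq:each}
\int U_q^\flat U_r^\flat\ll\frac{(\log R)^2}{HLA}.
\end{equation}
Put $T=A/H$. If the integral is non-zero, then there are kept numerators $j$ and $k$ for which $c=bj-ak$ satisfies $|(b-a)y_1+c|\le2T$. Thus $(b-a,c)$ gives a point of $\Lambda$ in the square $[-2T,2T]^2$.

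Suppose first that this square contains two linearly independent points of $\Lambda$. Then it contains $O(T^2H)=O(TA)$ points in all, so $b-a$ is confined to a set of $O(\min\{1,T\}A)$ integers. We apply Lemma~\ref{lem:young}, using $\tau(ab)^C\le\tau(a)^{2C}+\tau(b)^{2C}$. By~\eqref{eq:each}, the range contributes
\[
\ll\frac{N^{6/5}(\min\{1,T\}A^2)^{2/5}}{HLA}(\log R)^{O(1)}
\ll M^{6/5}L^{1/5}\frac{\min\{1,T\}^{2/5}}{T^{1/5}}(\log R)^{O(1)},
\]
and the last fraction is at most $1$.

Otherwise $(b-a,c)$ is a multiple of $(t_0,c_0)$, which rearranges to
\[
b(t_0j-c_0)=a(t_0k-c_0).
\]
So $a\mid t_0j-c_0$ and $b\mid t_0k-c_0$, and~\eqref{eq:keep} gives $u_R(ab)\le\Gamma^2$. We may therefore replace $1/A$ in~\eqref{eq:each} by $\Gamma(ab\,u_R(ab))^{-1/2}$. By Lemma~\ref{lem:gcd}(iii), the range contributes $\ll M\Gamma(\log R)^{O(1)}$.

Altogether $\|\sum U_q^\flat\|_2^2\ll M^2+(M^{6/5}L^{1/5}+M\Gamma)(\log R)^{O(1)}$. The proposition follows from the inequalities $M^{6/5}B\le M^2+B^{5/2}$ and $MB\le M^2+B^2$.
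\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $Q$ be large and $\Psi=\sum_{q\le Q}\mu_q$. By hypothesis, on $\mathcal C(H,L)$ we have $v_q\le v$ for some $v\ll L^{-1}\exp(-\frac12(\log\log H)^2)$. It follows that
\[
vL^{1/4}\Gamma(\log R)^{O(1)}\ll(\log HL)^{-3}.
\]
Indeed, if $L\le H$, then $\ell=\log\log H+O(1)$ and the left side is at most $\exp(-\ell^{5/4}+O(\ell))$. If $L>H$, it is $O(L^{-1/2})$. Now write $v_q=\int_0^v\mathbf 1_{v_q>t}\,dt$, apply Proposition~\ref{prop:onedim} for each $t$, and sum over $H$ and $L$. This gives
\begin{equation}\label{eq:weighted}
\Big\|\sum_{q\le Q}v_qU_q^\flat\Big\|_2\ll\Psi+\sum_{H,L}(\log HL)^{-3}\ll\Psi.
\end{equation}

Take a power of two $Y\in[\Psi,2\Psi)$, let $f_q^*$ be given by Proposition~\ref{prop:prune}, and put
\[
S_Q=\sum_{q\le Q}\min\{f_q^*,U_q^\flat V_q\}.
\]
The tight pairs contribute $O(\Psi)$ to $\int S_Q^2$. For the other pairs, Lemma~\ref{lem:overlap} in dimensions $1$ and $m-1$ gives
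\[
\int U_q^\flat U_r^\flat\int V_qV_r\le v_qv_r\int U_q^\flat U_r^\flat+O(E_1'+E_2),
\]
where $E_1'$ is $E_1$ with $\rho_q,\rho_r$ in place of $\sigma_q,\sigma_r$. Lemma~\ref{lem:sum}(a) applies to $E_1'$ because $\rho_q\le\mu_q^{1/m}$. Lemma~\ref{lem:sum}(b) applies by~\eqref{eq:kappa}, because $\sigma_q\le2\Pi(q)^{1/(m-1)}\varphi(q)/q$ and $\mu_q\ge(\psi_1(q)\varphi(q)/q)^m$. With~\eqref{eq:weighted} we conclude that $\int S_Q^2\ll\Psi^2$.

Hence $S_Q/\Psi$ converges weakly in $L^2$ to some $S$ along a subsequence. The $L^1$ distance from $S_Q$ to $\sum_{q\le Q}U_q^\flat V_q$ is $O(1/\Psi)$. By Lemma~\ref{lem:keep} and the equidistribution of reduced fractions, $\int S\chi\ge\frac13\int\chi$ for every continuous $\chi\ge0$. So $S\ge\frac13$ almost everywhere. On the other hand, $S_Q/\Psi\to0$ uniformly on each of the sets $\{\sum_qf_q\le k\}$, $k\in\NN$. All these sets are therefore null.
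\end{proof}

\section{Proof of Theorem \ref{thm:counter}}

As in the one-dimensional examples of~\cite{HR,HL}, the denominators are divisors of an integer with many prime factors. We arrange that most boxes have their first coordinate in a very small set. The mechanism is that of Erd\H{o}s's multiplication table argument: a typical product has atypically many prime factors.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Say $y_1=d/t$ with integers $d\ne0$ and $t\ge1$. Fix $\kappa'\in(\kappa,\frac12)$ and an integer $J\ge3$ such that
\[
\kappa'J^2<\Theta:=\Big(1-\frac1J\Big)\frac{(J-1)(J-2)}2.
\]
Let $Z$ be large in terms of these quantities. For $2\le i\le J-1$ put
\[
\cP_i=\{p:(i-1)Z<\ln\ln p\le iZ\},\qquad k_i=\lfloor e^{(J-i)Z}\rfloor.
\]
Then $\sum_{p\in\cP_i}1/p=Z+o(1)$ as $Z\to\infty$. All these primes exceed $\exp(e^Z)$, so $\#\cP_i>k_i$, and removing $k_i$ of them changes the sum by $o(1)$. Let $e_i(k)$ be the $k$th elementary symmetric function of the numbers $1/p$ with $p\in\cP_i$. Then
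\begin{equation}\label{eq:sym}
(k+1)e_i(k+1)\le2Z\,e_i(k).
\end{equation}

Let $P$ be the product of all these primes and of one larger prime $p_0$. Our \emph{block} consists of the integers $q=P/v$, where $v$ is a product of exactly $k_i$ distinct primes from each $\cP_i$. On the block define
\[
\psi_1(q)=\frac1{2v},\qquad\psi_2(q)=\dots=\psi_m(q)=\tfrac12w^{1/(m-1)},\qquad w=\exp(-\kappa'J^2Z^2).
\]
Since $\ln v\le Je^{JZ}$, condition~\eqref{eq:kappa} holds with implied constant $1$. Put $V=\sum_v1/v=\prod_ie_i(k_i)$, which is at most $1$ by~\eqref{eq:sym}. As $\varphi(P)/P\gg e^{-JZ}$, the sum $\Psi_0$ of the $\mu_q$ over the block satisfies
\begin{equation}\label{eq:mass}
Vwe^{-mJZ}\ll\Psi_0\le1.
\end{equation}

We claim that the union of the boxes belonging to the block has measure $o(\Psi_0)$, uniformly in $p_0$. Put $s=\lceil(1-1/J)Z\rceil$. Call a numerator $\bj$ of $q$ \emph{typical} if $\gcd(tj_1+d,q)$ has at least $s$ prime factors in every $\cP_i$. No prime factor of $q$ divides $dt$, so the events $p\mid tj_1+d$ with $p\mid q$ are independent and have probability exactly $1/(p-1)$. By Chebyshev's inequality, the boxes with atypical numerators have total measure $O(\Psi_0/Z)$.

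For a typical numerator, the first side of the box has length $1/P$ and centre $v(tj_1+d)/(tP)$. The integer $v(tj_1+d)$ is divisible by at least $k_i+s$ primes from every $\cP_i$. At most $tP\prod_ie_i(k_i+s)$ residues modulo $tP$ have this property. By~\eqref{eq:sym}, the union of all typical boxes therefore has measure at most
\[
t\prod_ie_i(k_i+s)\le tV\prod_i\Big(\frac{2Z}{k_i}\Big)^s=V\exp\big(-(\Theta+o(1))Z^2\big).
\]
This is $o(\Psi_0)$ by~\eqref{eq:mass} and the choice of $J$, which proves the claim.

For each $k\in\NN$, choose $Z$ so that the union has measure at most $2^{-k}\Psi_0$. Take blocks with this $Z$, each time with $p_0$ larger than all denominators used before, until the sum of their $\Psi_0$ lies in $[1,2]$. This is possible by~\eqref{eq:mass}. Let $\bpsi$ vanish outside all the blocks. Then $\sum\mu_q=\infty$, while the boxes of stage $k$ cover a set of measure at most $2^{1-k}$. The Borel--Cantelli lemma gives $\lambda(W_m'(\y,\bpsi))=0$.
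\end{proof}

\appendix
\section{Proof of Lemmas \ref{lem:gcd} and \ref{lem:young}}\label{sec:app}

Both lemmas follow from an inequality for a single prime. The idea that an exponent slightly above $\frac12$ forces concentration on one $p$-adic valuation comes from Green and Walker~\cite{GW} and from Hauke, Vazquez and Walker~\cite{HVW}. Let $0<\theta\le\frac14$, and define $s,s'$ by $1/s=\frac12+\theta$ and $1/s'=\frac12-\theta$.

\begin{lem}\label{lem:oneprime}
Let $c,d,e$ be non-negative, finitely supported sequences on $\ZZ$ with $\|c\|_s=\|d\|_s=1$, and let $t\ge\sum_{k\ne0}e_k$. Then $\Sigma=\sum_{i,j}e_{i-j}c_id_j$ satisfies
\begin{equation}\label{eq:A1}
\Sigma^{s'}\le e_0^{s'}+O_\theta(t^{s'}).
\end{equation}
If $e_0=1$ and $t>0$, then with an absolute implied constant,
\begin{equation}\label{eq:A2}
\Sigma\le1+O\Big(\min\Big\{t,\frac{t^2}{\theta\log(\theta/t)}\Big\}\Big).
\end{equation}
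\end{lem}

\begin{proof}
The numbers $x_i=(c_i^s+d_i^s)/2$ sum to $1$. Let the largest be $x_{i_0}=1-\xi$, and put $x=\min\{\xi,\frac12\}$. We have $c_id_i\le x_i^{1+2\theta}$, and $x_i\le x$ for $i\ne i_0$. Hence $\sum c_id_i\le1-x(1-x^{2\theta})$. After the entry $i_0$ is removed, $c$ and $d$ have $\ell^2$ norm at most $(2\xi)^{1/s}\le4x^{1/s}$. By the Cauchy--Schwarz inequality,
\[
\Sigma\le e_0\big(1-x(1-x^{2\theta})\big)+8tx^{1/s}.
\]
With $\beta=1-2^{-2\theta}$, the right side is at most $e_0(1-\beta x)^{1/s}+8t\beta^{-1/s}(\beta x)^{1/s}$, and H\"older's inequality gives~\eqref{eq:A1}.

For~\eqref{eq:A2} we may assume $x>0$. Put $z=x^{1/s}\in[x,2^{-1/2}]$. Then $x(1-x^{2\theta})=z^2(x^{-2\theta}-1)\ge2\theta z^2\ln(1/z)$. If $\Sigma>1$, it follows that $z\ln(1/z)<4t/\theta$, and so $z\ll t/(\theta\log(\theta/t))$. Now use $\Sigma\le1+8tz$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:young}]
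Take $\theta=\frac1{10}$. H\"older's inequality gives $(\sum_{k\ne0}e_k)^{s'}\ll\sum_{k\ne0}(1+|k|)^{s'}e_k^{s'}$. So for a large enough $C$, inequality~\eqref{eq:A1} implies the case $D=1$ of
\[
\sum_{\mathbf i,\bj\in\ZZ^D}e_{\mathbf i-\bj}c_{\mathbf i}d_{\bj}\le\|c\|_s\|d\|_s\bigg(\sum_{\mathbf k\in\ZZ^D}e_{\mathbf k}^{s'}\prod_{l=1}^D(1+|k_l|)^C\bigg)^{1/s'}.
\]
The general case follows by induction on $D$. Fix the last coordinates of $\mathbf i$ and $\bj$, apply the inductive hypothesis, and then apply the case $D=1$ to the three resulting sequences of norms.

Now identify positive rationals with their vectors of prime exponents. Take $c=d=\mathbf 1_\cQ$, and let $e$ be the indicator of the fractions $a/b$ with $(a,b)\in\mathcal S$ coprime. The weight attached to $a/b$ is $\tau(ab)^C$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gcd}]
The kernel is a product over primes, and $\|x\|_s\le R^{3\theta}\|x\|_2$. The same induction, now with~\eqref{eq:A2}, shows that we may take $B=R^{6\theta}e^{O(E)}$, where
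\[
E=\sum_p\min\Big\{t_p,\frac{t_p^2}{\theta\log(\theta/t_p)}\Big\}
\]
and $t_p$ is any upper bound for $2C\sum_{k\ge1}G(p^k)$. Primes with $t_p=0$ are omitted. In each case we split the sum at $p=\theta^{-2}$.

(i) Take $t_p\asymp p^{-1/2}$. Grouping the larger primes by $k=\lceil\ln(\theta^2p)\rceil$ and using Chebyshev's bound, we find
\[
E\ll\frac1{\theta\log(1/\theta)}+\frac1\theta\sum_{k\ge1}\frac1{k(k+\log(1/\theta))}=o(1/\theta)\qquad(\theta\to0).
\]
We may assume $\eps\le1$, and we choose $\theta=\eps/(12\sqrt{\log R})$.

(ii) Let $\theta=1/\log R$. We can take $t_p\ll1/p$ for $p\le\theta^{-2}$ and $t_p\ll p^{-3/4}$ for larger $p$. Hence $E\ll\log\log\log R$.

(iii) Let $\theta=1/\log R$. Only primes $p\le R$ occur, and we can take $t_p\asymp(\theta\ln p/p)^{1/2}$. For $p>\theta^{-2}$ we have $\log(\theta/t_p)\gg\log p$. Therefore
\[
E\ll\sum_{p\le\theta^{-2}}\frac{\ln p}p+\sum_{p\le R}\frac1p\ll\log\log R.\qedhere
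\]
\end{proof}

\end{document}
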